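\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\mathrm i}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On conditional asymptotic stability of the NLKG soliton at nonresonant powers: even solutions for $p>\frac97$, general solutions for $p>\frac75$}
\author{Claude}
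\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cuccagna, Maeda, Murgante and Scrobogna \cite{CMMS} proved that even solutions of the focusing pure power Nonlinear Klein--Gordon Equation on the line which stay close to the soliton converge to it locally, for $\frac53<p\le2$ and under a Fermi Golden Rule hypothesis. We remove this hypothesis and obtain the result for all $p>\frac97$ other than $\frac75,\frac53,3$. For all $p>\frac75$ other than $\frac32,\frac53,2,3$ we also remove the parity assumption. The omitted values are those with a threshold resonance. The main new tool is a Fermi Golden Rule of fractional order.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

This paper concerns the focusing Nonlinear Klein--Gordon Equation (NLKG) in dimension one,
\begin{equation}\label{nlkg}
\partial_t^2u_1-\partial_x^2u_1+u_1-f(u_1)=0,\qquad f(u)=|u|^{p-1}u,\qquad p>1 .
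\end{equation}
Dots and primes denote $\partial_t$ and $\partial_x$. Solutions are real pairs $\bm u=(u_1,u_2)=(u_1,\dot u_1)$ in $\cH=H^1\times L^2$, and we set $\|\bm u\|_{\cH_{-a}}=\|e^{-a|x|}(u_1,u_1',u_2)\|_{L^2}$. With $\alpha=\frac{p-1}2$, $\nu=\frac1\alpha$ and $\gamma=(1-c^2)^{-1/2}$, the soliton and its Lorentz boosts are
\[
Q(x)=\Big(\frac{p+1}2\Big)^{\frac1{p-1}}\sech^{\nu}(\alpha x),\qquad \bm Q_c(x)=\big(Q(\gamma x),-c\gamma Q'(\gamma x)\big).
\]

The soliton is unstable, so the question is whether a solution that stays near its translates for all $t\ge0$ must converge locally to a soliton. For even solutions this was proved by Krieger et al.\ \cite{KNS} for $p>5$, by Kowalczyk et al.\ \cite{KMM} for $p>3$, and by Li and L\"uhrmann \cite{LL} for $f(u)=u^2$. Our starting point is Cuccagna et al.\ \cite{CMMS}, on even solutions for $\frac53<p\le2$. There the Fermi Golden Rule (FGR), the nondegeneracy condition behind radiation damping \cite{Si,SW}, is a hypothesis, known to hold outside an unspecified discrete set of powers. Those authors note that $2<p<3$ is easier. They also note that their argument stops at $p=\frac53$: just below this value there is an eigenfunction $\varphi_4$ whose quadratic coefficient $Q^{p-2}\varphi_4^2$ grows exponentially. For the resonant power $p=3$ there are results on long finite time intervals \cite{LS,PP}.

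Without symmetry, the virial method has been developed for kinks of smooth scalar field models, by Kowalczyk et al.\ \cite{KMMV} with no internal mode and by Chen et al.\ \cite{CLY} with one. The latter paper reports independent work of Kowalczyk and Martel on several modes. We are not aware of a corresponding result for \eqref{nlkg}.

Here we prove the FGR, go below $p=\frac53$, and allow the soliton to move. The main difficulty comes from slowly decaying modes. At amplitude $r$, such a mode overtakes $Q$ at a distance $X\sim|\log r|$. It radiates from there, and the size of the radiation is a fractional power of $r$. The waves emitted at $x=X$ and $x=-X$ interfere, so a given harmonic may cancel. We show that the harmonics of order comparable to $X$ cannot all cancel, at the cost of a power of $|\log r|$. To afford this loss, we build a profile whose leading error is supported near the origin and is no larger than the radiation actually emitted.

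Several ideas come from earlier work. The notion of Refined Profile is that of \cite{CMS}. The virial argument and its bound for the pure power term are from \cite{KMM}, and a version for moving waves is in \cite{KMMV}. A velocity corrected through the momentum is used in the virial functional in \cite{CLY}. Our damping functional is modelled on Kowalczyk and Martel \cite{KM}. The use of a smoothing estimate in place of a second virial inequality is due to Cuccagna and Maeda \cite{CM1,CM2}.

\subsection{The linearization at $Q$ and the main result}

We write $\pair uv=\int_\R uv\,dx$. The operator $L=-\partial_x^2+1-pQ^{p-1}$ is of P\"oschl--Teller type, and the following facts are classical, see \cite{CGNT}. Its continuous spectrum is $[1,\infty)$ and its eigenvalues are
\[
\mu_j=1-(1-a_j)^2,\qquad a_j=(j-1)\alpha,\qquad 0\le j<\nu+1 .
\]
The normalized eigenfunction $\varphi_j$ has parity $(-1)^j$. It is $\sech^{\nu+1-j}(\alpha x)$ times a polynomial in $\tanh(\alpha x)$, and
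\begin{equation}\label{phias}
\varphi_j/Q=C_je^{a_jx}\big(1+O(e^{-2\alpha x})\big)\quad\text{for }x\ge0,\qquad C_j>0 .
\end{equation}
We have $\mu_0=:-\nu_0^2<0$, and $\varphi_1$ is a multiple of $Q'$. A threshold resonance, that is, a nonzero bounded solution of $Lu=u$, exists exactly when $\nu\in\mathbb N$, and it has parity $(-1)^{\nu+1}$.

We work in one of two settings.
\begin{description}
\item[(E)] The solution is even, $p>\frac97$ and $p\notin\{\frac75,\frac53,3\}$. Equivalently, $\nu<7$ and $\nu\neq1,3,5$.
\item[(G)] There is no symmetry, $p>\frac75$ and $p\notin\{\frac32,\frac53,2,3\}$. Equivalently, $\nu<5$ and $\nu\notin\mathbb N$.
\end{description}
Let $\cJ$ be the set of integers $j$ with $2\le j<\nu+1$, restricted to even $j$ in (E). We call $j\in\cJ$ \emph{regular} if $2a_j<p$, which means $\nu>2j-4$, and \emph{rough} otherwise. If $\nu<1$ then $\cJ$ is empty. The other cases are as follows.
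\[
\begin{array}{c|cccc|cccc}
&\multicolumn{4}{c|}{\text{(E)}}&\multicolumn{4}{c}{\text{(G)}}\\
\nu&(1,3)&(3,4]&(4,5)&(5,7)&(1,2)&(2,3)&(3,4)&(4,5)\\\hline
\text{regular}&2&2&2,4&2,4&2&2,3&2,3&2,3,4\\
\text{rough}&-&4&-&6&-&-&4&5
\end{array}
\]
So there is at most one rough mode, which we denote by the index $*$. If it exists, then $p<\frac53$ and $p<p/a_*\le2$, with equality only for $p=\frac32$. If it does not exist, all terms involving it are to be omitted. The frequencies $\lambda_j=\sqrt{\mu_j}$, $j\ge2$, are increasing and strictly concave in $j$. They exceed $\frac12$, because $\lambda_2^2=(2\nu-1)/\nu^2>\frac14$ for $1<\nu<7$.

For $z\in\C^{\cJ}$, let $z_{\rm reg}$ collect the regular coordinates, and write $z_*=re^{\im\theta}$. The profile $\bm\Phi(c,z)=\bm Q_c+O(|z|)$ in the next statement is defined in \eqref{Phi}.

\begin{theorem}\label{main}
Assume {\rm(E)} or {\rm(G)} and let $a>0$. There are $\delta_0,C>0$ with the following property. Let $\bm u\in C^0([0,\infty),\cH)$ be a solution of \eqref{nlkg} with
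\begin{equation}\label{hyp}
\delta:=\sup_{t\ge0}\inf_{y\in\R}\|\bm u(t,\cdot+y)-\bm Q_0\|_{\cH}\le\delta_0 .
\end{equation}
Then there are $C^1$ functions $y,c,z$ such that $\bm u(t,\cdot+y(t))=\bm\Phi(c(t),z(t))+\bm\eta(t)$, with
\begin{equation}\label{main1}
\int_0^\infty\Big(\|\bm\eta\|_{\cH_{-a}}^2+|z_{\rm reg}|^4+\frac{|z_*|^{2p/a_*}}{|\log|z_*||^{2p+3}}\Big)dt\le C\delta^2 .
\end{equation}
As $t\to+\infty$ we have $z(t)\to0$, the functions $c(t)$ and $\dot y(t)$ have a common limit $c_+=O(\delta)$, and
\begin{equation}\label{main2}
\|\bm u(t,\cdot+y(t))-\bm Q_{c_+}\|_{\cH_{-a}}\to0 .
\end{equation}
In setting {\rm(E)}, $y=c=c_+=0$.
\end{theorem}

\begin{remark}
For $\frac53<p\le2$, setting (E) gives the main theorem of \cite{CMMS} without its FGR hypothesis. One would like the conclusion for every $p>1$, and we do not obtain this. Section \ref{sec:smooth} needs the absence of a threshold resonance. Moreover, just below $\frac97$ in (E), and just below $\frac75$ in (G), there are two rough modes. Their combination frequencies in general accumulate at the threshold, and our construction of a localized profile fails.
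\end{remark}

\begin{remark}
Solutions satisfying \eqref{hyp} come from the usual shooting argument, as in \cite{KMM}. Let $\bm Y_\pm=(\varphi_0,\pm\nu_0\varphi_0)$. For every $\bm\varepsilon\in\cH$ of small norm $d>0$ there is $s=O(d)$ such that the datum $\bm Q_0+\bm\varepsilon+s\bm Y_+$ gives a solution with $\delta\lesssim d$.

Indeed, write $\bm u(t,\cdot+y)=\bm Q_0+\bm v$ with $\pair{v_1}{Q'}=0$, and let $b_\pm$ be the components of $\bm v$ along $\bm Y_\pm$. For some $\epsilon>0$ we have $\dot b_\pm=\pm\nu_0b_\pm+O(\|\bm v\|_\cH^{1+\epsilon})$. Energy conservation gives $\|\bm v\|_\cH\lesssim\|\bm v(0)\|_\cH+|b_+|+|b_-|$. Hence $\|\bm v\|_\cH\lesssim d$ as long as $|b_+|\le d$, and $b_+$ can leave $[-d,d]$ only transversally. Let $s$ vary so that $b_+(0)$ goes from $-d$ to $d$. By connectedness, for some $s$ it never leaves.
\end{remark}

\subsection{The refined profile and the Fermi Golden Rule}

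Throughout, $\epsilon>0$ is an exponent depending only on $p$, which may decrease from line to line. We set
\[
e^{\im\lambda s}z=(e^{\im\lambda_js}z_j)_{j\in\cJ},\qquad DZ(z)=\partial_s\big|_{s=0}Z(e^{\im\lambda s}z),\qquad \rho(z)=|z_{\rm reg}|^2+r^{p/a_*},
\]
and we take $|z|$ small, so that $|z|^2\le\rho$. Let
\[
H(s)=f(1+s)-1-ps,\qquad b_n(s)=\frac1{2\pi}\int_0^{2\pi}H(s\cos\theta)\cos(n\theta)\,d\theta\quad(n\ge0).
\]
For a function $v(z,x)$ we have
\begin{equation}\label{expand}
(D^2-\partial_x^2+1)(Q+v)-f(Q+v)=(D^2+L)v-Q^pH(v/Q).
\end{equation}

\begin{lemma}
Let $1<p<2$ and $\Delta=H(s+t)-H(s)-H(t)$. Uniformly in $s,t\in\R$ and in $n$,
\begin{align}
|\Delta|&\lesssim|s||t|^\vartheta&&\text{for }p-1\le\vartheta\le1,\label{Ha}\\
|\Delta-H''(0)st|&\lesssim|st|(|s|+|t|)^\vartheta&&\text{for }0\le\vartheta\le1,\label{Hb}\\
|b_n(s)|+|sb_n'(s)|&\lesssim|s|^\vartheta&&\text{for }p\le\vartheta\le3,\ n\ne0,2,\label{Hc}\\
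\textstyle\sum_n\langle n\rangle^\epsilon\big(\langle n\rangle|b_n(s)|+|sb_n'(s)|\big)&\lesssim|s|^\vartheta&&\text{for }p\le\vartheta\le2.\label{Hd}
\end{align}
\end{lemma}

\begin{proof}
$H$ is smooth on $[-\frac12,\frac12]$, $H(0)=0$, and $|H'(s)|\lesssim\min(|s|,|s|^{p-1})$. For $|s|,|t|\le\frac14$, \eqref{Ha}--\eqref{Hc} follow from Taylor's formula, since $\cos^2\theta$ contains only the harmonics $0$ and $2$. In the remaining cases they follow from
\[
|\Delta|\lesssim\min(|s|,|t|)\max(|s|,|t|)^{p-1},\qquad |b_n(s)|+|sb_n'(s)|\lesssim|s|^p .
\]

For \eqref{Hd} we use a classical argument of Zygmund. The function $u(\theta)=H'(s\cos\theta)$ has at most four arcs of monotonicity. So its supremum and its total variation are $O(|s|^{\vartheta-1})$, and so is its H\"older seminorm of order $p-1$. Multiplying the $L^1$ and $L^\infty$ bounds for $u(\cdot+t)-u$ gives $\|u(\cdot+t)-u\|_{L^2}\lesssim|s|^{\vartheta-1}|t|^{p/2}$. Thus every Sobolev norm of $u$ of order less than $p/2$ is $O(|s|^{\vartheta-1})$. Since $p/2>1/2$, we get $\sum\langle n\rangle^\epsilon|\hat u(n)|\lesssim|s|^{\vartheta-1}$. Finally, $b_n'(s)$ and $\im nb_n(s)$ are the Fourier coefficients of $u\cos\theta$ and $-su\sin\theta$, and $|b_0(s)|\lesssim|s|^\vartheta$.
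\end{proof}

Let $V=\sum_{j\text{ regular}}\Re z_j\,\varphi_j$ and $V_*=\Re z_*\,\varphi_*$. Both are annihilated by $D^2+L$. We approximate their nonlinear interaction by
\[
N=\tfrac12f''(Q)V^2+Q^pH(V_*/Q)+\iota f''(Q)VV_*,
\]
where $\iota=1$ if $p=\frac32$ and $\iota=0$ otherwise. Then $N=\Re\sum_kN_k$ with $DN_k=\im\omega_kN_k$, and the terms are of two kinds:
\begin{itemize}
\item finitely many positive multiples of $z_jz_lf''(Q)\varphi_j\varphi_l$ and $z_j\bar z_lf''(Q)\varphi_j\varphi_l$, all with $j\ge l$ and $a_j+a_l<p$, for which $\omega_k=\lambda_j\pm\lambda_l$;
\item the harmonics $(2-\delta_{n0})e^{\im n\theta}Q^pb_n(r\varphi_*/Q)$, $n\ge0$, for which $\omega_k=n\lambda_*$.
\end{itemize}
Since $b_n(-s)=(-1)^nb_n(s)$, each $N_k$ is even or odd in $x$. It is even if $\omega_k=0$, and always in (E).

Let $\cK=\{k:\omega_k>1\}$. The $\omega_k$ with $k\in\cK$ are pairwise distinct. Indeed, $\lambda_*$ is the largest of the $\lambda_j$ with $j\in\cJ$, and $\lambda_2+\lambda_4<2\lambda_3$ by concavity. They are therefore uniformly separated from each other and from $1$. If $k\notin\cK$, then either $\omega_k<\frac12$, or $N_k$ is the harmonic $n=1$, whose index we call $k_1$.

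Let $\mathsf e(x,\xi)=e^{\im\xi x}q(x,\xi)$ be the Jost solution of $L\mathsf e=(1+\xi^2)\mathsf e$, with $q\to1$ as $x\to+\infty$. For real $\xi$ bounded away from $0$, its Volterra equation \cite{DT} gives
\begin{equation}\label{jost}
|\partial_x^l(q-1)|\le C_l|\xi|^{-1}\ \text{ on }\R\quad(l\ge0),\qquad |q-1|\lesssim e^{-2\alpha x}\ \text{ for }x\ge0 .
\end{equation}
For $k\in\cK$ put $\xi_k=(\omega_k^2-1)^{1/2}$ and $g_k=\Re(e^{\im\phi_k}\mathsf e(\cdot,\xi_k))$. The real phase $\phi_k$ is chosen so that $g_k$ has the parity of $N_k$. By \eqref{jost} we can take $\phi_k=O(1/\omega_k)$ when this parity is even.

Fix a smooth even $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. Then $\pair{\chi g_k}{g_k}\sim1$ uniformly in $k$. Define
\[
w_k(z)=\frac{\pair{N_k}{g_k}}{\pair{\chi g_k}{g_k}},\qquad W=\Re\sum_{k\in\cK}w_kg_k,\qquad \sigma(z)=\Big(\sum_{k\in\cK}|w_k(z)|^2\Big)^{1/2}.
\]
The number $\sigma$ measures the emitted radiation.

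\begin{lemma}[Refined profile]\label{profile}
There are $\kappa>0$ and a real function $\Psi(z,x)$, even in $x$ in setting {\rm(E)}, such that $U=Q+V+V_*+\Psi$ satisfies
\begin{equation}\label{Ueq}
(D^2-\partial_x^2+1)U-f(U)=-\chi W+E,\qquad |E|\lesssim\rho^{1+\epsilon}e^{-4\kappa|x|}.
\end{equation}
The functions $\Psi$, $\Psi'$ and $D\Psi$ are $C^1$ in $(z,x)$. They are $O(|z|e^{-4\kappa|x|})$, with $|z|^2$ in place of $|z|$ if there is no rough mode. Their first derivatives are $O(|z|^\epsilon e^{-4\kappa|x|})$. Furthermore,
\begin{equation}\label{wsum}
\sum_{k\in\cK}\omega_k|w_k|\lesssim|z|,\qquad\sum_{k\in\cK}|\nabla_zw_k|\lesssim|z|^\epsilon .
\end{equation}
\end{lemma}

\begin{proof}
If $\cJ$ is empty, take $\Psi=0$. So let $p<3$, and let $\kappa$ be small in terms of $p$. By \eqref{phias}, and by \eqref{Hd} with $\vartheta=(p-4\kappa)/a_*$, the $N_k$ are $C^1$ in $z$ and
\begin{equation}\label{Nsum}
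\sum_k\langle\omega_k\rangle^{1+\epsilon}|N_k|\lesssim\rho^{1-4\kappa/p}e^{-4\kappa|x|},\qquad
\sum_k\langle\omega_k\rangle^{\epsilon}|\nabla_zN_k|\lesssim|z|^\epsilon e^{-4\kappa|x|}.
\end{equation}
Here $\rho^{1-4\kappa/p}\lesssim|z|$, and this factor can be replaced by $|z|^2$ if there is no rough mode. In particular \eqref{wsum} holds.

\emph{Step 1: construction of $\Psi$.} Let $k\in\cK$. The function $\tilde N_k=N_k-w_k\chi g_k$ is orthogonal to $g_k$. By parity it is then orthogonal to all solutions of $Lg=\omega_k^2g$. Set
\[
\Psi_k(x)=-\xi_k^{-1}\int_x^\infty\Im\big(\overline{\mathsf e(x,\xi_k)}\,\mathsf e(s,\xi_k)\big)\tilde N_k(s)\,ds .
\]
Then $(L-\omega_k^2)\Psi_k=\tilde N_k$. By the orthogonality, $-\int_x^\infty$ can be replaced by $\int_{-\infty}^x$. Therefore
\[
\omega_k|\Psi_k(x)|+|\Psi_k'(x)|\lesssim\int_{|s|\ge|x|}|\tilde N_k(s)|\,ds .
\]

For the finitely many $k\notin\cK$ put $\tilde N_k=N_k$, except that $\tilde N_{k_1}=N_{k_1}-\pair{N_{k_1}}{\varphi_*}\varphi_*$. In each case $\tilde N_k$ is orthogonal to $\ker(L-\omega_k^2)$. Let $\Psi_k\in H^2$ be the solution of $(L-\omega_k^2)\Psi_k=\tilde N_k$ orthogonal to this kernel. The identity
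\[
\Psi_k=(1-\omega_k^2-\partial_x^2)^{-1}(\tilde N_k+pQ^{p-1}\Psi_k)
\]
gives $|\Psi_k|+|\Psi_k'|\lesssim e^{-4\kappa|x|}\|e^{4\kappa|x|}N_k\|_{L^\infty}$.

For every $k$, the map $N_k\mapsto\Psi_k$ is linear, preserves parity and does not depend on $z$. So it commutes with $\nabla_z$, and $D\Psi_k=\im\omega_k\Psi_k$. The equation for $\Psi_k$ bounds $\Psi_k''$. By \eqref{Nsum}, the series $\Psi=\Re\sum_k\Psi_k$ and all the derivatives in the statement converge uniformly and satisfy the stated bounds.

\emph{Step 2: the error.} By \eqref{expand}, the identity in \eqref{Ueq} holds with
\[
E=\Big[N-Q^pH\Big(\frac{V+V_*}Q\Big)\Big]+Q^p\Big[H\Big(\frac{V+V_*}Q\Big)-H\Big(\frac{V+V_*+\Psi}Q\Big)\Big]-\Re\pair{N_{k_1}}{\varphi_*}\varphi_* .
\]
Let $\bar a<\min(1,p/2)$ be the largest regular $a_j$. Put $s=V/Q$ and $t=V_*/Q$, so that $|s|\lesssim|z_{\rm reg}|e^{\bar a|x|}$ and $|t|\lesssim re^{a_*|x|}$. The first term of $E$ is
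\[
-Q^p\big(H(s)-\tfrac12H''(0)s^2\big)-Q^p\big(\Delta-\iota H''(0)st\big).
\]
We have $|H(s)-\frac12H''(0)s^2|\lesssim|s|^\vartheta$ for $\max(2,p)\le\vartheta\le3$. We take $\vartheta$ slightly above $\max(2,p)$, so that $\vartheta\bar a<p$ and $|z_{\rm reg}|^\vartheta\le\rho^{1+\epsilon}$. If $2a_*>p$, we use \eqref{Ha} with $p/2<a_*\vartheta<p-\bar a$, and note that $|z_{\rm reg}|r^\vartheta\le\rho^{1/2+a_*\vartheta/p}$. If $2a_*=p$, then $\iota=1$ and $\rho=|z|^2$, and we use \eqref{Hb} with a small $\vartheta>0$. So the first term of $E$ satisfies the bound in \eqref{Ueq}.

Let $p_0=\min(1,p-1)$. Since $f'$ is locally H\"older of order $p_0$, the second term is
\[
O(|z|^{p_0}|\Psi|)=O\big(\rho^{p_0/2+1-4\kappa/p}e^{-4\kappa|x|}\big).
\]
Finally, \eqref{Hc} with $\vartheta$ slightly above $p/a_*$ gives $|\pair{N_{k_1}}{\varphi_*}|\lesssim r^\vartheta\le\rho^{1+\epsilon}$.
\end{proof}

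The next statement replaces the FGR hypothesis of \cite{CMMS}. It is proved in Section \ref{sec:fgr}.

\begin{proposition}[Fermi Golden Rule]\label{fgr}
For small $z$ we have $\sigma(z)\gtrsim|z_{\rm reg}|^2+r^{p/a_*}|\log r|^{-p-3/2}$.
\end{proposition}

In particular $\sigma\gtrsim\rho|\log\rho|^{-p-3/2}$, and so
\begin{equation}\label{Esmall}
|E|\lesssim|z|^\epsilon\sigma(z)e^{-4\kappa|x|}.
\end{equation}

\section{The main estimates and the proof of Theorem \ref{main}}

For a function $Z(z,x)$ define its boost by $Z^c(z,x)=Z(e^{-\im\lambda\gamma cx}z,\gamma x)$, and let $D_c=\gamma^{-1}D-c\partial_x$. Then $D_cZ^c=\gamma(DZ-cZ')^c$ and $\partial_xZ^c=\gamma(Z'-cDZ)^c$. Hence
\begin{equation}\label{lorentz}
(D_c^2-\partial_x^2)Z^c=\big((D^2-\partial_x^2)Z\big)^c .
\end{equation}
We set
\begin{equation}\label{Phi}
\bm\Phi(c,z)=(U^c,D_cU^c),\qquad S=(\chi W)^c .
\end{equation}

Let $\bm u$ satisfy \eqref{hyp}. We write $\bm u(t,\cdot+y)=\bm\Phi(c,z)+\bm\eta$ and require
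\begin{equation}\label{orth}
\pair{\eta_1}{\varphi_j}=\pair{\eta_2}{\varphi_j}=0\quad\text{for all }j\ge1 .
\end{equation}
In (E) we take $y=c=0$, and the conditions with odd $j$ are automatic. Up to sign, the linearization of $\bm\eta$ in $(y,c,z)$ at the soliton is the map
\begin{equation}\label{M0}
\bm m=(m_y,m_c,m_z)\mapsto\bm M^0=-(m_y,m_c)Q'+\sum_{j\in\cJ}(\Re m_{z,j},-\lambda_j\Im m_{z,j})\varphi_j .
\end{equation}
So the implicit function theorem gives $y,c,z$ with $|c|+|z|+\|\bm\eta\|_\cH\lesssim\delta$. They are $C^1$ in $t$, because $\pair{u_i(t)}{\varphi_j(\cdot-y)}$ is $C^1$ in $(t,y)$.

From now on $\bm m=(\dot y-c,\ \dot c,\ \dot z-\im\gamma^{-1}\lambda z)$ and $\bm M=-m_y\bm\Phi'+m_c\partial_c\bm\Phi+m_z\cdot\nabla_z\bm\Phi$. By \eqref{Ueq} and \eqref{lorentz},
\begin{equation}\label{eta}
\begin{aligned}
\dot\eta_1&=\dot y\eta_1'+\eta_2-M_1,\\
\dot\eta_2&=\dot y\eta_2'+\eta_1''-\eta_1+f(\Phi_1+\eta_1)-f(\Phi_1)+S-E^c-M_2 .
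\end{aligned}
\end{equation}
Decrease $\kappa$ so that all the $\varphi_j$ and $|\Phi_1|^{\min(1,p-1)}$ are $O(e^{-4\kappa|x|})$. Lemma \ref{profile} and the H\"older continuity of $f'$ give
\begin{align}
|\bm\Phi-\bm Q_c|+|(\Phi_1-Q^c)'|&\lesssim|z|e^{-3\kappa|x|},\label{b0}\\
|\bm M-\bm M^0|+|(M_1-M_1^0)'|&\lesssim\delta^\epsilon|\bm m|e^{-3\kappa|x|},\label{b1}\\
|f(\Phi_1+\eta_1)-f(\Phi_1)-f'(Q^c)\eta_1|&\lesssim\delta^\epsilon|\eta_1|,\label{b2}\\
|f(\Phi_1+\eta_1)-f(\Phi_1)-f(\eta_1)|&\lesssim e^{-3\kappa|x|}|\eta_1| .\label{b3}
\end{align}

Let $A\ge\max(2/a,4/\kappa)$ be large, let $\zeta=e^{-|x|/A}$, and set
\[
\cN(t)=\|\zeta^2\eta_1'\|_{L^2}+A^{-1}\|\zeta^2\bm\eta\|_{L^2}+\|e^{-\kappa|x|}\bm\eta\|_{L^2}+\sigma(z).
\]
Then $\|\bm\eta\|_{\cH_{-\kappa}}\lesssim\cN\lesssim\delta$. For $T>0$, we denote by $\|\cdot\|_T$ the $L^2$ norm on $[0,T]$ or on $[0,T]\times\R$. Implicit constants do not depend on $A,\delta,T$, while $C_A$ may depend on $A$. We choose $\delta_0$ after $A$, so that every factor $C_A\delta^\epsilon$ below is at most $A^{-1}$.

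\begin{proposition}[Modulation]\label{pmod}
We have $\|S\|_{L^2}\lesssim\sigma$ and $|\bm m|\lesssim\sigma+\delta^\epsilon\cN$. In particular $|\dot y|\lesssim\delta$.
\end{proposition}

\begin{proposition}[Radiation damping]\label{pdamp}
We have $\|\sigma\|_T\lesssim C_A\delta+A^{-1/4}\|\cN\|_T$.
\end{proposition}

\begin{proposition}[Virial estimate]\label{pvir}
We have $\|\cN\|_T\lesssim C_A\delta+\|e^{-\kappa|x|}\eta_1\|_T+\|\sigma\|_T$.
\end{proposition}

\begin{proposition}[Smoothing estimate]\label{psm}
We have $\|e^{-\kappa|x|}\eta_1\|_T\lesssim C_A\delta+\|\sigma\|_T+A^{-1/2}\|\cN\|_T$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{pdamp}--\ref{psm} give $\|\cN\|_T\lesssim C_A\delta+A^{-1/4}\|\cN\|_T$. Fix $A$ large and let $T\to\infty$. Then $\int_0^\infty\cN^2\le C\delta^2$, and Proposition \ref{fgr} gives \eqref{main1}. Since $\dot z$ is bounded, \eqref{main1} implies $z\to0$.

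Let $\mathfrak e$ be the energy density of Section \ref{sec:vir} and let $e(t)=\int\zeta^4\mathfrak e(\bm\eta)\,dx\sim\|\bm\eta\|_{\cH_{-2/A}}^2$. By \eqref{cons}, $e+|\dot e|\le C_A\cN^2$, which is integrable. So $e\to0$, and hence $\cN\to0$ and $\bm m\to0$. The function $\tilde c$ of Lemma \ref{center} has an integrable derivative, so it has a limit $c_+$. By the same lemma $c-\tilde c\to0$. Thus $c\to c_+$ and $\dot y\to c_+$, and \eqref{b0} gives \eqref{main2}.
\end{proof}

\section{Proof of Proposition \ref{fgr}: the Fermi Golden Rule}\label{sec:fgr}

For a regular $j$, the term $N_k=\frac14z_j^2f''(Q)\varphi_j^2$ has $\omega_k=2\lambda_j$. So Proposition \ref{fgr} follows from the next two lemmas.

\begin{lemma}
Let $j$ be regular and let $g\neq0$ be an even solution of $Lg=4\lambda_j^2g$. Then $\pair{Q^{p-2}\varphi_j^2}g\ne0$.
\end{lemma}

\begin{proof}
Let $s=\sech(\alpha x)$. For real $l$,
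\[
\nu^2(L-1)s^l=-l^2s^l+(l-\nu-1)(l+\nu+2)s^{l+2}.
\]
Since $j$ is regular, the moments $P_n=\pair{s^{\nu+2n}}g$ converge for $n\ge2-j$. Pair the above identity with $g$ and use $\nu^2\lambda_j^2=2(j-1)\nu-(j-1)^2$. This gives
\[
P_{n+1}=R_nP_n,\qquad R_n=\frac{2\big((n+2j-2)\nu+n^2-(j-1)^2\big)}{(2n-1)(\nu+n+1)} .
\]
As $n\to\infty$ we have $P_n/\int s^{\nu+2n}\to g(0)\ne0$. Hence $P_{2-j}\neq0$.

Up to constant factors, $Q^{p-2}=s^{2-\nu}$ and
\[
\varphi_2=s^{\nu-1}\Big(1-\frac{2\nu+1}{2\nu}s^2\Big),\qquad
\varphi_3=\tanh(\alpha x)\,s^{\nu-2}\Big(1-\frac{2\nu+1}{2(\nu-1)}s^2\Big),
\]
\[
\varphi_4=s^{\nu-3}(1-d_1s^2+d_2s^4),\qquad d_1=\frac{2\nu-1}{\nu-2},\quad d_2=\frac{4\nu^2-1}{4(\nu-1)(\nu-2)} .
\]
With these normalizations, let $\Lambda_j=\pair{Q^{p-2}\varphi_j^2}g/P_{2-j}$. The recursion gives
\begin{align*}
\Lambda_2&=1+\frac{2(4\nu^2-1)}{\nu(\nu+1)}-\frac{3(2\nu+1)(4\nu^2-1)}{\nu(\nu+1)(\nu+2)}=-\frac{15\nu^3-7\nu^2-6\nu+1}{\nu(\nu+1)(\nu+2)},\\
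\Lambda_3&=7+\frac{12(4\nu^2-1)}{\nu(\nu+1)}-\frac{8(2\nu+1)^2(5\nu-3)}{\nu(\nu+1)(\nu+2)}=-\frac{105\nu^2-53\nu-58}{(\nu+1)(\nu+2)} .
\end{align*}
These are negative for $\nu>1$ and $\nu>2$ respectively.

For $j=4$ we have $\nu>4$. Then $d_2\ge1$, $0<d_1\le2d_2$, and
\[
R_{-2}=-\tfrac{2(4\nu-5)}{5(\nu-1)}\le-1,\quad R_{-1}=-\tfrac{2(5\nu-8)}{3\nu}\le-2,\quad R_0=-\tfrac{6(2\nu-3)}{\nu+1}\le-6,\quad R_1=\tfrac{2(7\nu-8)}{\nu+2}\ge6 .
\]
With $\Pi=|R_{-2}R_{-1}R_0|$ we obtain
\begin{align*}
\Lambda_4&=1+2d_1|R_{-2}|+(d_1^2+2d_2)|R_{-2}R_{-1}|+2d_1d_2\Pi-d_2^2\Pi R_1\\
&\le d_2^2\Pi\big(\tfrac1{12}+\tfrac13+1+4-6\big)<0 .\qedhere
\end{align*}
\end{proof}

In the next lemma we index $w_k,g_k,\xi_k,\phi_k$ by the order $n$ of the harmonic.

\begin{lemma}
For every small $r>0$ there is an even $n\sim|\log r|$ with $|w_n|\gtrsim r^{p/a_*}|\log r|^{-p-3/2}$.
\end{lemma}

\begin{proof}
Let $n\ge4$ be even, so that the harmonic is even in $x$. Define $X$ by $C_*r=e^{-a_*X}$.

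\emph{Step 1: reduction to a Mellin transform.} We use \eqref{phias}, \eqref{jost}, and \eqref{Hc} with $a_*\vartheta=p+\epsilon$, where $\epsilon<2\alpha$. For $x\ge0$, and uniformly in $n$, they give
\[
Q^pb_n(r\varphi_*/Q)g_n=Ce^{-px}b_n(e^{a_*(x-X)})\cos(\xi_nx+\phi_n)+O\big(e^{-(2\alpha-\epsilon)x}e^{-(p+\epsilon)X}\big),
\]
with $C>0$. By \eqref{Hc}, the main term has integral $O(e^{-(p+\epsilon)X})$ over $x<0$. Substituting $s=e^{a_*(x-X)}$, we get
\begin{equation}\label{wn}
|w_n|\gtrsim e^{-pX}\Big(\big|\Re(e^{\im(\xi_nX+\phi_n)}I_n)\big|-Ce^{-\epsilon X}\Big),\qquad I_n=\int_0^\infty b_n(s)s^{-\mu-1}ds,
\end{equation}
where $\mu=(p-\im\xi_n)/a_*$.

\emph{Step 2: computation of $I_n$.} First let $\mu$ be any number with $p<\Re\mu<2$. By Fubini's theorem, and since $n$ is even,
\[
I_n=\frac1\pi\int_0^{\pi/2}\cos^\mu\theta\,\cos(n\theta)\,d\theta\ \int_0^\infty\big(H(s)+H(-s)\big)s^{-\mu-1}ds .
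\]
The first integral is given in \cite[(5.12.5)]{NIST}. In the second we integrate by parts twice, using $H''(s)=p(p-1)|1+s|^{p-3}(1+s)$. With $\mathrm B$ the Beta function, the result is
\begin{multline}\label{In}
I_n=\frac{2^{-\mu-1}\Gamma(\mu+1)}{\Gamma(1+\frac{\mu+n}2)\Gamma(1+\frac{\mu-n}2)}\cdot\frac{p(p-1)}{\mu(\mu-1)}\\
\times\big[\mathrm B(2-\mu,\mu-p)+\mathrm B(2-\mu,p-1)-\mathrm B(\mu-p,p-1)\big].
\end{multline}
By \eqref{Hc} and analyticity, this formula persists for $p<\Re\mu<3$, $\Im\mu<0$. So it also covers the case $p/a_*=2$.

\emph{Step 3: large $n$.} With $\tau=\lambda_*/a_*$ we have $\mu=p/a_*-\im\tau n+O(1/n)$. Put $v=-\im\tau$ and $v_\pm=(v\pm1)/2$, none of which is real. By Stirling's formula, the first factor in \eqref{In} is $Cn^{-1/2}\varpi^n(1+o(1))$, where $C\neq0$ and
\[
\varpi=2^{-v}v^vv_+^{-v_+}v_-^{-v_-}.
\]
Since $|v_+|=|v_-|$ and $\arg v_++\arg v_-=-\pi$, we have $|v_+^{v_+}v_-^{v_-}|=e^{-\pi\tau/2}=|v^v|$. Hence $|\varpi|=1$.

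The first Beta function in \eqref{In} is exponentially small. The other two give
\[
\Gamma(p-1)\big((\im\tau n)^{1-p}-(-\im\tau n)^{1-p}\big)+o(n^{1-p})=-2\im\,\Gamma(p-1)\sin(\pi\alpha)(\tau n)^{1-p}+o(n^{1-p}),
\]
and $\sin(\pi\alpha)\neq0$. So $I_n=C'n^{-p-3/2}\varpi^n(1+o(1))$ with $C'\ne0$. As $\phi_n\to0$, we conclude that, uniformly in $X$,
\begin{equation}\label{cos}
\Re(e^{\im(\xi_nX+\phi_n)}I_n)=|C'|n^{-p-3/2}(\cos t_n+o(1)),\qquad t_n=\xi_nX+n\arg\varpi+\arg C' .
\end{equation}

\emph{Step 4: three harmonics cannot all cancel.} Choose an even integer $l=X/(3\pi\lambda_*)+O(1)$. Since $\xi_n=n\lambda_*-(2n\lambda_*)^{-1}+O(n^{-3})$,
\[
t_l-2t_{2l}+t_{3l}=-\frac X{6l\lambda_*}+O(X^{-2})\longrightarrow-\frac\pi2\qquad\text{as }X\to\infty .
\]
If $t_l,t_{2l},t_{3l}$ were all within $\frac\pi{10}$ of $\frac\pi2+\pi\mathbb Z$, the left side would be within $\frac{2\pi}5$ of $\pi\mathbb Z$. This is false for large $X$. So $|\cos t_n|\ge\sin\frac\pi{10}$ for some $n\in\{l,2l,3l\}$. For this $n$, \eqref{wn} and \eqref{cos} give $|w_n|\gtrsim e^{-pX}X^{-p-3/2}$.
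\end{proof}

\section{Proof of Proposition \ref{pmod}: the modulation equations}

We recall Ingham's inequalities \cite{In}. If the real numbers $\tau_k$ are uniformly separated, then $\int_I|\sum c_ke^{\im\tau_kx}|^2dx\lesssim\sum|c_k|^2$ on any bounded interval $I$. The reverse inequality holds when $|I|$ is large enough. The constants depend only on the separation and on $|I|$.

For $k\in\cK$ let $G_k(x)=e^{-\im\omega_k\gamma cx}g_k(\gamma x)$, so that $W^c=\Re\sum w_kG_k$. By \eqref{jost},
\begin{equation}\label{Gk}
G_k=\sum_\pm e^{\im\tau_k^\pm x}q_k^\pm(\gamma x),\qquad\tau_k^\pm=\gamma(\pm\xi_k-c\omega_k),\qquad\big|\partial_x^l\big(q_k^\pm-\tfrac12e^{\pm\im\phi_k}\big)\big|\le C_l\,\omega_k^{-1}.
\end{equation}
Since $d\xi/d\omega>1$ and $c$ is small, each of the two sequences $\tau_k^\pm$ is uniformly separated, and $|\tau_k^\pm|\sim\omega_k$.

Let $\|u\|_\star=\sum_{l\in\mathbb Z}\|u\|_{L^2(l,l+1)}$. Apply the dual form of Ingham's upper bound on each unit interval, and use $\sum\omega_k^{-2}<\infty$ for the remainders in \eqref{Gk}. This gives the first of the bounds
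\begin{equation}\label{bessel}
\|\pair u{G_k}\|_{\ell^2(\cK)}\lesssim\|u\|_\star,\qquad\|\omega_k\pair u{G_k}\|_{\ell^2(\cK)}\lesssim\|u\|_\star+\|u'\|_\star .
\end{equation}
The second follows in the same way after one integration by parts. By duality, the first gives $\|S\|_{L^2}\lesssim\sigma$.

Now pair \eqref{eta} with $\varphi_j$, $j\ge1$. By \eqref{orth},
\begin{align*}
\pair{M_1}{\varphi_j}&=-\dot y\pair{\eta_1}{\varphi_j'},\\
\pair{M_2}{\varphi_j}&=-\dot y\pair{\eta_2}{\varphi_j'}+\pair{f(\Phi_1+\eta_1)-f(\Phi_1)-f'(Q)\eta_1+S-E^c}{\varphi_j}.
\end{align*}
By \eqref{M0} and \eqref{b1}, the left sides control $|\bm m|$. By \eqref{b2}, \eqref{Esmall} and $f'(Q^c)-f'(Q)=O(\delta)$, the right sides are $O((\delta^\epsilon+|\bm m|)\cN+\sigma)$. Since $\cN\lesssim\delta$, the proposition follows.\qed

\section{Proof of Proposition \ref{pdamp}: radiation damping}

Let $\chi_A=\chi(\cdot/A)$, $\bm v=\chi_A\bm\eta$ and $L_c=-\partial_x^2+1-f'(Q^c)$. By \eqref{eta},
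\begin{equation}\label{veq}
\dot{\bm v}=\mathcal A_c\bm v+m_y\bm v'+(0,S)-\bm M^0+\bm R,\qquad\mathcal A_c\bm v=(cv_1'+v_2,\ cv_2'-L_cv_1),
\end{equation}
where
\begin{multline*}
\bm R=\bm M^0-\chi_A\bm M-\dot y\chi_A'\bm\eta-\big(0,\,2\chi_A'\eta_1'+\chi_A''\eta_1\big)\\
+\big(0,\,\chi_A\,[f(\Phi_1+\eta_1)-f(\Phi_1)-f'(Q^c)\eta_1-E^c]\big).
\end{multline*}
We claim that
\begin{equation}\label{Rest}
\|\langle x/A\rangle(R_1,R_1',R_2)\|_{L^2}\lesssim A^{-1}\cN .
\end{equation}
For $2\chi_A'\eta_1'+\chi_A''\eta_1$ this holds because $\zeta\sim1$ on $[-2A,2A]$. The term $(1-\chi_A)\bm M^0$ contributes $O(e^{-\kappa A}\cN)$. All other terms contribute at most $C_A\delta^\epsilon\cN$, by \eqref{b1}, \eqref{b2}, \eqref{Esmall} and Proposition \ref{pmod}.

For $k\in\cK$ consider the linear form
\[
\ell_k(\bm v)=\pair{v_2-cv_1'-\im\gamma^{-1}\omega_kv_1}{G_k}.
\]

\begin{lemma}\label{forms}
We have $\ell_k(\mathcal A_c\bm v)=-\im\gamma^{-1}\omega_k\ell_k(\bm v)$. Moreover,
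\begin{gather*}
\|\ell_k(\bm v)\|_{\ell^2(\cK)}\le C_A\cN,\qquad\|\ell_k(\bm R)\|_{\ell^2(\cK)}\lesssim A^{-1/2}\cN,\qquad\|\ell_k(\bm M^0)\|_{\ell^2(\cK)}\lesssim\delta\cN,\\
|\ell_k(\bm v')|+|(\partial_c\ell_k)(\bm v)|\le C_A\omega_k\cN .
\end{gather*}
\end{lemma}

\begin{proof}
Put $\tilde G_k=(\im\gamma^{-1}\omega_k-c\partial_x)G_k$, so that $\ell_k(\bm v)=\pair{v_2}{G_k}-\pair{v_1}{\tilde G_k}$. As in \eqref{lorentz}, $(\im\gamma^{-1}\omega_k-c\partial_x)\tilde G_k=-L_cG_k$. The identity follows by integration by parts.

The first two bounds follow from \eqref{bessel}, \eqref{Rest} and $\|u\|_\star\lesssim A^{1/2}\|\langle x/A\rangle u\|_{L^2}$.

For the third, regard $\ell_k(\bm M^0)$ as a function of $c$, with $\bm m$ fixed. It vanishes at $c=0$, because $\pair{\varphi_j}{g_k}=0$. Its derivative in $c$ is $O(|\bm m|/\omega_k)$, by \eqref{Gk} and repeated integration by parts against the Schwartz functions $\varphi_j$.

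Finally, $\ell_k(\bm v')=-\pair{v_2-cv_1'}{G_k'}-\im\gamma^{-1}\omega_k\pair{v_1'}{G_k}$, and $|G_k'|+|\partial_cG_k|\le C_A\omega_k$ on the support of $\bm v$. This handles every term in the last bound except $\omega_k\pair{v_1}{\partial_cG_k}$. For that term we integrate by parts once, using \eqref{Gk}.
\end{proof}

Let $J=\Re\sum_{k\in\cK}w_k(z)\ell_k(\bm v)$, so that $|J|\le C_A\delta^2$. We have
\[
\tfrac d{dt}w_k=\im\gamma^{-1}\omega_kw_k+m_z\cdot\nabla_zw_k .
\]
In $\dot J$, the first term cancels the contribution of $\mathcal A_c\bm v$. By \eqref{veq}, Lemma \ref{forms} and \eqref{wsum}, which also justify termwise differentiation,
\[
\dot J=\Theta^2+O(A^{-1/2}\cN^2),\qquad\Theta(c,z)^2:=\pair S{W^c}=\gamma^{-1}\int\chi(x)\,W(e^{-\im\lambda cx}z,x)^2dx .
\]
Hence
\begin{equation}\label{Theta}
\|\Theta\|_T^2\lesssim C_A\delta^2+A^{-1/2}\|\cN\|_T^2 .
\end{equation}

It remains to pass from $\Theta$ to $\sigma$. The numbers $\pm\omega_k$ are uniformly separated. We apply Ingham's lower bound in $s$, for each fixed $x$. For a fixed large $T_0$ it gives
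\[
\int_0^{T_0}\Theta(c,e^{\im\lambda s/\gamma}z)^2ds\gtrsim\sum_{k\in\cK}|w_k(z)|^2\pair{\chi g_k}{g_k}\gtrsim\sigma(z)^2 .
\]
By \eqref{wsum}, the function $\Theta\ge0$ is Lipschitz in $(c,z)$, with constant $O(\delta^\epsilon)$ for $|z|\lesssim\delta$. By the definition of $\bm m$, for $0\le s\le T_0$,
\[
|c(t+s)-c(t)|+|z(t+s)-e^{\im\lambda s/\gamma(t)}z(t)|\lesssim\int_t^{t+T_0}|\bm m| .
\]
Therefore $\sigma(z(t))^2\lesssim\int_t^{t+T_0}(\Theta^2+\delta^{2\epsilon}\cN^2)$. Integrate this over $0\le t\le T-T_0$, and use $\sigma\lesssim\delta$ on the rest of $[0,T]$. With \eqref{Theta}, this proves the proposition.\qed

\section{Proof of Proposition \ref{pvir}: the virial estimate}\label{sec:vir}

We regard \eqref{eta} as the NLKG for $\bm\eta$ with a localized force:
\begin{equation}\label{forced}
\dot\eta_1=\dot y\eta_1'+\eta_2+h_1,\qquad\dot\eta_2=\dot y\eta_2'+\eta_1''-\eta_1+f(\eta_1)+h_2 .
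\end{equation}
By \eqref{b1}, \eqref{b3}, \eqref{Esmall} and Proposition \ref{pmod},
\begin{equation}\label{hest}
\mathfrak h:=\|e^{2\kappa|x|}(h_1,h_1',h_2)\|_{L^2}\lesssim\|e^{-\kappa|x|}\eta_1\|_{L^2}+\sigma+\delta^\epsilon\cN\lesssim\cN .
\end{equation}
Consider the densities $\mathfrak p(\bm\eta)=\eta_1'\eta_2$ and
\[
\mathfrak e(\bm\eta)=\frac{\eta_2^2+\eta_1'^2+\eta_1^2}2-\frac{|\eta_1|^{p+1}}{p+1},\qquad
\mathfrak s(\bm\eta)=\frac{\eta_2^2+\eta_1'^2-\eta_1^2}2+\frac{|\eta_1|^{p+1}}{p+1}.
\]
In the sense of distributions, as one checks by mollifying in $x$,
\begin{equation}\label{cons}
(\partial_t-\dot y\partial_x)\mathfrak e=\mathfrak p'+\varrho_1,\qquad(\partial_t-\dot y\partial_x)\mathfrak p=\mathfrak s'+\varrho_2,\qquad\int\langle x\rangle(|\varrho_1|+|\varrho_2|)\lesssim\mathfrak h\cN .
\end{equation}
Here $\varrho_1=\eta_2h_2+\eta_1'h_1'+(\eta_1-f(\eta_1))h_1$ and $\varrho_2=h_1'\eta_2+\eta_1'h_2$.

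The errors $\dot c$ and $\dot y-c$ are only $O(\cN)$, and the virial identity needs $O(\cN^2)$. So we first correct the center and the velocity.

\begin{lemma}\label{center}
There are $C^1$ functions $\tilde y,\tilde c$ such that
\[
|\tilde y-y|\lesssim\delta,\qquad|\tilde c-c|\lesssim|z|+\cN,\qquad|\dot{\tilde y}-\tilde c|+|\dot{\tilde c}|\lesssim\cN^2 .
\]
\end{lemma}

\begin{proof}
Set
\[
\mathcal E=\int\big(\mathfrak e(\bm\Phi+\bm\eta)-\mathfrak e(\bm\eta)\big),\quad
\mathcal P=\int\big(\mathfrak p(\bm\Phi+\bm\eta)-\mathfrak p(\bm\eta)\big),\quad
\mathcal X=\int x\big(\mathfrak e(\bm\Phi+\bm\eta)-\mathfrak e(\bm\eta)\big).
\]
The integrands are exponentially localized. By \eqref{b0} we have $\mathcal X=O(\delta)$ and
\[
(\mathcal E,\mathcal P)=\gamma\|Q'\|_{L^2}^2\,(1,-c)+O(|z|+\cN).
\]
The densities of $\bm\Phi+\bm\eta$ satisfy \eqref{cons} with $\varrho_1=\varrho_2=0$. Hence $\dot{\mathcal E}$, $\dot{\mathcal P}$ and $\dot{\mathcal X}+\dot y\mathcal E+\mathcal P$ are $O(\cN^2)$. It suffices to take $\tilde c=-\mathcal P/\mathcal E$ and $\tilde y=y+\mathcal X/\mathcal E$.
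\end{proof}

In the rest of this section we replace $\bm\eta(t,x)$ by $\bm\eta(t,x+\tilde y-y)$, and likewise for $h_1,h_2$. Then \eqref{forced} and \eqref{cons} hold with $\dot{\tilde y}$ in place of $\dot y$, and the weighted norms change by bounded factors. Note that $|\eta_1(t,0)|\lesssim\cN$. Put $\varsigma=\operatorname{sign}x$, $\beta=1-\tilde c^2$, and
\[
Z=\eta_1'+\tilde c\eta_2,\qquad Y=\zeta(Z-\beta A^{-1}\varsigma\eta_1),\qquad\cD=A\delta^2+\|\mathfrak h\|_T\|\cN\|_T+A^{-1}\|\cN\|_T^2 .
\]

\emph{Step 1: three identities.} For $\omega=e^{-2b|x|}$ with $0<b\le1$, \eqref{forced} and Lemma \ref{center} give
\begin{equation}\label{id1}
\frac d{dt}\int\omega\eta_1\eta_2=\int\omega\big(\eta_2^2-\eta_1'^2-\eta_1^2+|\eta_1|^{p+1}\big)-\int\omega'\eta_1Z+O(\mathfrak h\cN+\delta^2\cN^2).
\end{equation}
Let $\psi(x)=\int_0^x\zeta^2$, so that $|\psi|\le\min(|x|,A)$, and define
\[
I=\beta^{-1}\int\psi\,(\mathfrak p+\tilde c\,\mathfrak e)+\frac12\int\zeta^2\eta_1\eta_2=O(A\delta^2).
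\]
By \eqref{cons}, the derivative of the first term is $-\beta^{-1}\int\zeta^2(\mathfrak s+2\tilde c\,\mathfrak p+\tilde c^2\mathfrak e)+O(\mathfrak h\cN+A\delta^2\cN^2)$. Also
\[
\mathfrak s+2\tilde c\,\mathfrak p+\tilde c^2\mathfrak e=Z^2+\frac\beta2\Big(\eta_2^2-\eta_1'^2-\eta_1^2+\frac{2|\eta_1|^{p+1}}{p+1}\Big).
\]
Combining this with \eqref{id1} for $\omega=\zeta^2$, we get
\begin{equation}\label{id2}
-\dot I=\frac1\beta\int Y^2+\frac1A\int\varsigma\zeta\eta_1Y-\frac{p-1}{2(p+1)}\int\zeta^2|\eta_1|^{p+1}+O(\mathfrak h\cN+A\delta^2\cN^2).
\end{equation}
Next let $l,s\ge2$. Use $\tilde c(\tilde c\eta_1'+\eta_2)=Z-\beta\eta_1'$, and integrate the term containing $\eta_1'$ by parts on each half line. This gives
\begin{multline}\label{id3}
\frac d{dt}\Big(\tilde c\int\varsigma\zeta^l|\eta_1|^s\Big)=s\int\varsigma\zeta^{l-1}|\eta_1|^{s-2}\eta_1Y+\beta\,\frac{s-l}A\int\zeta^l|\eta_1|^s\\
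+2\beta|\eta_1(t,0)|^s+O(\delta\cN^2).
\end{multline}

\emph{Step 2: the bound on $Y$.} We integrate \eqref{id3} over $[0,T]$. The choice $(l,s)=(2,2)$ gives $A^{-1}|\iint\varsigma\zeta\eta_1Y|\lesssim\cD$. Let $K=\iint\zeta^2|\eta_1|^{p+1}$ and take $(l,s)=(2,p+1)$. The term at $x=0$ has a favorable sign, so
\[
K\lesssim A\delta^{\frac{p-1}2}K^{1/2}\|Y\|_T+\cD,\qquad\text{and hence}\qquad K\lesssim A^2\delta^{p-1}\|Y\|_T^2+\cD .
\]
Inserting these two bounds in the time integral of \eqref{id2}, we obtain $\|Y\|_T^2\lesssim\cD$.

\emph{Step 3: conclusion.} The choice $(l,s)=(4,2)$ gives $A^{-2}\|\zeta^2\eta_1\|_T^2\lesssim A^{-1}\|\zeta^2\eta_1\|_T\|Y\|_T+\cD$. Therefore
\[
A^{-2}\|\zeta^2\eta_1\|_T^2+\|\zeta^2Z\|_T^2\lesssim\cD .
\]
Now integrate \eqref{id1} and substitute $\eta_1'=Z-\tilde c\eta_2$. This gives
\[
\|e^{-b|x|}\eta_2\|_T^2\lesssim\|e^{-b|x|}Z\|_T^2+\|e^{-b|x|}\eta_1\|_T^2+\cD .
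\]
With $b=2/A$ we get $A^{-2}\|\zeta^2\eta_2\|_T^2\lesssim\cD$. Since $A|\tilde c|\le1$, also $\|\zeta^2\eta_1'\|_T^2\lesssim\cD$. Using $b=\kappa$ as well, we arrive at
\[
\|\cN\|_T^2\lesssim\cD+\|e^{-\kappa|x|}\eta_1\|_T^2+\|\sigma\|_T^2 .
\]
For large $A$, the proposition follows from \eqref{hest} and Young's inequality.\qed

\section{Proof of Proposition \ref{psm}: the smoothing estimate}\label{sec:smooth}

Let $P$ be the projection onto the continuous spectral subspace of $L$. In setting (E), all operators are restricted to even functions.

\begin{lemma}\label{kato}
Let $\bm v\in C^0([0,T],\cH)$ satisfy $\bm v(0)=0$ and
\begin{equation}\label{lin}
\dot v_1=v_2+F_1,\qquad\dot v_2=-Lv_1+F_2+F_3',\qquad F_i\in L^2([0,T]\times\R).
\end{equation}
In setting {\rm(E)}, assume that $F_1,F_2$ are even and that $F_3=0$. Then $\|e^{-\kappa|x|}Pv_1\|_T\lesssim\sum_i\|F_i\|_{L^1_xL^2_t}$.
\end{lemma}

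\begin{proof}
We claim that for $\Im\tau>0$ the kernel $K_\tau(x,s)$ of $(L-\tau^2)^{-1}P$ satisfies
\begin{equation}\label{ker}
\langle\tau\rangle|K_\tau(x,s)|+|\partial_sK_\tau(x,s)|\lesssim\langle x\rangle .
\end{equation}
We treat each parity separately, on $[0,\infty)$. Write $\tau^2=1+\xi^2$ with $\Im\xi\ge0$. Let $\psi$ solve $L\psi=\tau^2\psi$, with $(\psi,\psi')(0)=(1,0)$ in the even case and $(0,\langle\xi\rangle)$ in the odd case. For $x\ge0$ the Volterra equations give
\[
|\mathsf e|+\langle\xi\rangle^{-1}|\mathsf e'|\lesssim e^{-x\Im\xi},\qquad|\psi|+\langle\xi\rangle^{-1}|\psi'|\lesssim\langle x\rangle e^{x\Im\xi}.
\]
The kernel of $(L-\tau^2)^{-1}$ is $\psi(\min(x,s))\,\mathsf e(\max(x,s))/\mathsf w$, where $\mathsf w=\psi'\mathsf e-\psi\mathsf e'$.

The Wronskian $\mathsf w$ is continuous on $\Im\xi\ge0$, and $|\mathsf w|/|\xi|\to1$ at infinity. It does not vanish for real $\xi\ne0$, because there $\Im(\bar{\mathsf e}\mathsf e')=\xi$. It does not vanish at $\xi=0$, because (E) and (G) exclude a resonance of the relevant parity. Its other zeros correspond to eigenvalues. So $|\mathsf w|\gtrsim\langle\xi\rangle$ when $\tau^2$ lies outside small discs around the $\mu_j$, and there the resolvent kernel satisfies \eqref{ker}. So do the kernels $\varphi_j(x)\varphi_j(s)/(\mu_j-\tau^2)$, and hence so does $K_\tau$. Inside the discs $K_\tau$ is holomorphic in $\tau^2$, so the maximum principle completes the proof of \eqref{ker}.

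Extend the $F_i$ by zero for $t>T$, and extend $\bm v$ as a solution. Then $Pv_1$ is bounded in $L^2$, and for $\Im\tau>0$ the transforms $\hat u(\tau)=\int_0^\infty e^{\im\tau t}u\,dt$ satisfy
\[
\widehat{Pv_1}=(L-\tau^2)^{-1}P\big(-\im\tau\hat F_1+\hat F_2+\hat F_3'\big).
\]
Use \eqref{ker}, Minkowski's inequality and Plancherel's theorem, and let $\Im\tau\to0$. We get $\|Pv_1(\cdot,x)\|_{L^2_t}\lesssim\langle x\rangle\sum_i\|F_i\|_{L^1_xL^2_t}$, which implies the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{psm}]
By \eqref{veq}, $\bm v=\chi_A\bm\eta$ solves \eqref{lin} with
\[
F_1=\dot yv_1'-M_1^0+R_1,\qquad F_2=(L-L_c)v_1+S-M_2^0+R_2,\qquad F_3=\dot yv_2 .
\]
We have $\|u\|_{L^1_xL^2_t}\lesssim A^{1/2}\|\langle x/A\rangle u\|_T$, while $S$ and $\bm M^0$ are localized independently of $A$. So \eqref{Rest} and Proposition \ref{pmod} give
\[
\mathcal F:=\sum_i\|F_i\|_{L^1_xL^2_t}\lesssim\|\sigma\|_T+A^{-1/2}\|\cN\|_T .
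\]
Lemma \ref{kato}, applied to $\min(t,1)\bm v$, yields $\|e^{-\kappa|x|}Pv_1\|_T\lesssim C_A\delta+\mathcal F$.

For the unstable direction, put $b_\pm=\pair{v_2\pm\nu_0v_1}{\varphi_0}=O(\delta)$. By \eqref{lin}, $\|\dot b_\pm\mp\nu_0b_\pm\|_T\lesssim\mathcal F$. Multiplying $\dot b_\pm\mp\nu_0b_\pm$ by $b_\pm$ and integrating gives $\|b_\pm\|_T\lesssim\delta+\mathcal F$. The same bound then holds for $\pair{v_1}{\varphi_0}$.

Finally, for $j\ge1$, \eqref{orth} gives $\pair{v_1}{\varphi_j}=\pair{v_1-\eta_1}{\varphi_j}$. Hence
\[
|\pair{v_1}{\varphi_j}|\lesssim\|e^{-\kappa|x|}(v_1-\eta_1)\|_{L^2}\lesssim Ae^{-\kappa A/2}\cN .
\]
Adding these contributions proves the proposition.
\end{proof}

\end{document}
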